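\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\dd}{\mathrm d}
\newcommand{\g}{\mathrm g}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sech}{\operatorname{sech}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{\sc Theorem}
\newtheorem*{maincor}{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Ricci flow singularities and negative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed negatively curved manifolds, in every dimension $n\geq4$, whose Ricci flow becomes singular in finite time.
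\end{abstract}

\maketitle

\section{Introduction}

The first thing one needs to know about a solution of Hamilton's Ricci flow~\cite{ham82},
\begin{equation}\label{eq:RF}
\frac{\partial\g}{\partial t}=-2\Ric_\g,
\end{equation}
is whether it exists for all time. Positive scalar curvature on a closed manifold forces a singularity, and a positive curvature operator forces the manifold to shrink to a round point~\cite{bw}. Negatively curved metrics begin by expanding in every direction. This raises a basic question: \emph{does the Ricci flow of a closed manifold with $\sec<0$ exist for all time?}

The answer is affirmative in many situations. For surfaces, this is due to Hamilton~\cite{ham88}. For K\"ahler metrics, negative curvature makes the canonical bundle ample, by Wu and Yau~\cite{wy} and Tosatti and Yang~\cite{ty}, so the flow is immortal~\cite{tz}. Ye~\cite{ye} proved convergence for pinched metrics, under hypotheses that involve further global invariants. Among noncompact manifolds with $\sec\le0$, long-time existence holds for homogeneous metrics on $\R^n$, by Lafuente~\cite{laf}, and for rotationally symmetric asymptotically hyperbolic metrics, by Bahuaud and Woolgar~\cite{bahw}.

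In the other direction, Ricci flow is not expected to respect $\sec<0$, which led Chow and Hamilton~\cite{ch} to propose a different flow in dimension $3$. Farrell and Ontaneda~\cite{fo} showed that in high dimensions it can fail to converge smoothly, even from arbitrarily pinched metrics, but their topological argument does not decide whether singularities occur. The neckpinches of Simon~\cite{simon} and Angenent and Knopf~\cite{ak} start from metrics that already have a neck, and hence some positively curved planes. To the best of our knowledge, no singularity was known to arise from $\sec<0$ in any dimension. We show that they do arise, even if the curvature operator is negative-definite:

\begin{mainthm}
For every $n\geq4$ there is $R>0$ with the following property. Every closed hyperbolic $n$-manifold that contains an embedded ball of radius $R$ carries a nonempty $C^\infty$-open set of metrics with negative curvature operator, and in particular with $\sec<0$, whose Ricci flows become singular in finite time.
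\end{mainthm}

Closed hyperbolic manifolds exist in all dimensions~\cite{borel}, and by residual finiteness each of them has a finite cover to which the Theorem applies. The obstruction to long-time existence is local, so it can be repeated at smaller and smaller scales:

\begin{maincor}
For every $n\geq4$ there is a complete metric on $\R^n$ with negative curvature operator from which no complete Ricci flow starts, however short the time interval.
\end{maincor}

In contrast, every surface can be flowed~\cite{gt}, and so can every complete manifold with nonnegative curvature operator~\cite{crw}. The Corollary relies on the recent pseudolocality theorem of Huang and Peng~\cite{hp} for flows of unbounded curvature; the Theorem does not.

Our strategy resembles the proof by Bettiol and Krishnan~\cite{bk} that Ricci flow does not preserve $\sec\geq0$ on closed $4$-manifolds. They start with a highly symmetric metric having many flat planes, and use isometries to reduce \eqref{eq:RF} to equations for a few warping functions. They then observe that the flow immediately destroys the concavity of one of these functions. Loss of convexity under a heat equation also underlies the noncompact examples of Ni~\cite{ni}.

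Here the initial metric contains a large piece of a warped product $\Hy^2\times_bS^{n-2}$, where $b$ is huge, convex and slowly varying. Thus all planes other than the base are almost flat. The new point is that the loss of convexity can be followed explicitly for a very long time, during which the base expands and $b$ essentially solves a transport equation. The graph of $b$ is initially a valley sloping down to $\{b=0\}$. The flow raises the floor where the sides of the valley are steeper, until $b$ acquires a local minimum. The spheres near this minimum form a neck, and we prove that the flow cannot outlive it. The argument does not need the ambient manifold to have any symmetry.

Two natural cases are left open: dimension $3$, and metrics whose curvature is pinched close to $-1$.

Section~\ref{sec:warped} collects formulas for warped products and for the hyperbolic plane. The initial metrics are built in Section~\ref{sec:examples}. Their evolution is studied in Section~\ref{sec:flow}, which ends with the proofs of the Theorem and the Corollary.

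\section{Warped products over surfaces}\label{sec:warped}

Throughout, $n\geq4$ and $p=n-2$.

\subsection{Warped product metrics}
Let $(\Sigma,\g_\Sigma)$ be a surface with Gauss curvature $K$, let $b=e^u$ be a positive function on $\Sigma$, and consider
\begin{equation}\label{eq:warped}
\g=\g_\Sigma+b^2\,\g_{S^p}
\end{equation}
on $\Sigma\times S^p$, where $\g_{S^p}$ is the unit round metric. Let $e_1,e_2$ be an orthonormal eigenbasis of $\Hess b$, and let $e_\alpha$, $\alpha\geq3$, be orthonormal and tangent to $S^p$. By the formulas in~\cite{bo}, the bivectors $e_1\wedge e_2$, $e_i\wedge e_\alpha$ and $e_\alpha\wedge e_\beta$ diagonalize the curvature operator, with respective eigenvalues
\begin{equation}\label{eq:curv}
K,\qquad -\frac{\Hess b\,(e_i,e_i)}{b},\qquad\frac{1-|\nabla b|^2}{b^2}.
\end{equation}
So the curvature operator is negative if and only if $K<0$, $\Hess b>0$ and $|\nabla b|>1$.

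\begin{remark}\label{rem:ansatz}
Every $\mathsf O(p+1)$-invariant metric on $\Sigma\times S^p$ has the form \eqref{eq:warped}. Indeed, the isotropy group $\mathsf O(p)$ acts trivially on $T\Sigma$, acts irreducibly on $TS^p$, and contains $-\mathrm{Id}$. As in~\cite{bk}, this is what keeps the Ansatz valid along the flow.
\end{remark}

\subsection{The hyperbolic plane}
Write the metric of $\Hy^2$ in Fermi coordinates $(z,r)\in\R^2$ as $\gamma_0=\dd r^2+\cosh^2r\,\dd z^2$. Let $o=(0,0)$ and $w=\log\cosh r$. In the orthonormal frame $\{\partial_r,\sech r\,\partial_z\}$,
\[
\Hess w=\begin{pmatrix}\sech^2r&0\\0&\tanh^2r\end{pmatrix},\qquad
\Hess z=-\tanh r\,\sech r\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
In particular $w$ is convex, and for all $j\geq1$ we have
\begin{equation}\label{eq:zw}
\Delta w=1,\quad\Delta z=0,\quad\langle\nabla z,\nabla w\rangle=0,\quad|\nabla^jw|\leq C_j,\quad|\nabla^jz|\leq C_je^{-w}.
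\end{equation}

Given $L>0$, let $\rho$ be the signed distance to the geodesic $\{z=-L\}$, so that $\sinh\rho=\cosh r\,\sinh(z+L)$. All covariant derivatives of $\rho$ are bounded, and
\begin{equation}\label{eq:rho}
\Hess\rho=\tanh\rho\,(\gamma_0-\dd\rho^2),\qquad
\rho-L=z+w+O\big(e^{-2(z+L)}\big)\ \text{ if }z+L\geq1.
\end{equation}

\section{On the negatively curved examples}\label{sec:examples}

\subsection{The model metric}
We fix three functions on $\R$.
\begin{itemize}
\item The function $f(X)=\frac12\big(X+\sqrt{1+X^2}\big)$. It satisfies $f>0$, $0<f'<1$, $f'\geq\frac12$ on $[0,\infty)$, and $f''=\frac12(1+X^2)^{-3/2}$. Also, $|f^{(j)}(X)|\leq C_jX^{-2}$ for $X\leq-1$ and $j\geq1$.
\item A smooth function $m_0\geq0$ supported in $[0,2]$, with $m_0(1)=1$.
\item A smooth function $\lambda$ with $|\lambda|\leq\frac34$, $\lambda(x)=2x$ for $|x|\leq\frac14$, and $\lambda'=0$ for $|x|\geq1$.
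\end{itemize}
The construction depends on $\varepsilon,\delta\in(0,1)$ and a large integer $s$, chosen in this order. Set
\[
m=\varepsilon m_0,\qquad k=3/\varepsilon,\qquad a=k/s,\qquad L=s^5.
\]

\begin{lemma}\label{lem:convex}
If $\varepsilon$ is small enough, then for all large $s$ the function
\[
f\big(a(\rho-L)\big)+a\,m(az)\,w
\]
has positive-definite Hessian on $\{\rho>0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:rho}, the first term has Hessian $af'\tanh\rho\,(\gamma_0-\dd\rho^2)+a^2f''\dd\rho^2$, which is positive-definite if $\rho>0$. The second term is supported in $\{0\leq az\leq2\}$. On this set $-1\leq a(\rho-L)\leq3+w$ for large $s$, so the first Hessian is at least $c\,a^2(1+w)^{-3}\gamma_0$. The Hessian of the second term is
\[
a\,m\Hess w+a^2m'\,(\dd z\otimes\dd w+\dd w\otimes\dd z+w\Hess z)+a^3m''w\,\dd z^2,
\]
which is at least $-C\varepsilon a^2(1+w)e^{-w}\gamma_0$ by \eqref{eq:zw}. The constants $c,C>0$ do not depend on $\varepsilon$ or $s$, so the sum is positive-definite for small $\varepsilon$.
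\end{proof}

Fix such an $\varepsilon$. From now on, constants $c,C,C_j$ are independent of $\delta$ and $s$, and $s$ is assumed to be large in terms of $\delta$. For $0\leq\sigma\leq s$, define on $\Hy^2$
\begin{equation}\label{eq:V}
V(\cdot,\sigma)=1+\lambda\Big(\frac\rho L-1\Big)+\delta\Big[f\big(a(\rho-L+\sigma)\big)+a\,m(az)\,(w+\sigma)\Big]\geq\frac14.
\end{equation}
The \emph{model metric} on $N=\Hy^2\times S^p$ is
\[
\g_s=\gamma_0+e^{2s}\,V(\cdot,0)^2\,\g_{S^p}.
\]
Let $\pi\colon N\to\Hy^2$ be the projection, and put $N_s=\pi^{-1}(B(o,s^4))$. The parameter $\sigma$ will be a logarithmic time, in which $V$ nearly solves the heat equation.

\begin{lemma}\label{lem:V}
For $0\leq\sigma\leq s$ and $j\geq0$,
\[
\|\nabla V\|_{C^j(\Hy^2)}\leq C_j\delta a,\qquad\|(\partial_\sigma-\Delta_{\gamma_0})V\|_{C^j(\Hy^2)}\leq C_j\delta a^2.
\]
\end{lemma}

\begin{proof}
All derivatives of the term containing $\lambda$ are $O(1/L)$, which is negligible. The first estimate then follows from \eqref{eq:zw}, because $a(w+\sigma)e^{-w}\leq C$. By \eqref{eq:zw} and \eqref{eq:rho}, applying $\partial_\sigma-\Delta_{\gamma_0}$ to the square bracket in \eqref{eq:V} gives
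\[
af'\,(1-\tanh\rho)-a^2f''-a^3m''\,(w+\sigma)\,|\nabla z|^2.
\]
The last two terms are $O(a^2)$ in $C^j$. So is the first: where $\rho\geq L/2$ we have $1-\tanh\rho=O(e^{-L})$, where $\rho\leq L/2$ we have $f'=O((aL)^{-2})$, and the same bounds hold for derivatives.
\end{proof}

At $\sigma=s$ the function $V$ is far from convex. To see this, use the \emph{slow coordinates}
\[
\xi=(Z,Y)=(az,ar)\colon\Hy^2\to\R^2,
\]
which form a diffeomorphism with $|\dd\xi|\leq Ca$. If $\sigma=s+O(1)$ and $\xi$ stays in a bounded set, then \eqref{eq:rho} shows that $V=1+\delta G(\xi)+o(1)$ as $s\to\infty$, where
\begin{equation}\label{eq:G}
G(Z,Y)=f(Z+|Y|+k)+m(Z)\,(|Y|+k).
\end{equation}
Consider the triangle $D=\{Z\geq1,\ Z+|Y|\leq6\}$. At the interior point $(2,0)$ we have $G=f(2+k)$. On the side $Z=1$ we have $G\geq f(1+k)+\varepsilon k\geq f(2+k)+2$. On the other two sides, $G\geq f(6+k)\geq f(2+k)+2$. Therefore
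\begin{equation}\label{eq:well}
\min_DG<\min_{\partial D}G.
\end{equation}

\subsection{\texorpdfstring{$\R^n$}{Euclidean space}}
We now close up the spheres far down the valley.

\begin{proposition}\label{prop:Rn}
For large $s$, the manifold $(N_s,\g_s)$ is isometric to a relatively compact open subset of a complete metric on $\R^n$ with negative curvature operator.
\end{proposition}

\begin{proof}
For $\rho\geq\rho_1:=3L/4$, let $\Phi(\rho)=e^s\big[2\rho/L-1+\delta f(a(\rho-L))\big]$. Then
\[
\Phi(\rho_1)=e^s\big(\tfrac12+o(1)\big),\qquad\Phi'(\rho_1)=e^s\,\tfrac{2+o(1)}{L},
\]
so $1<\Phi(\rho_1)/\rho_1<\Phi'(\rho_1)$. Hence $\Phi$ extends smoothly to $[0,\infty)$ with $\Phi=\sinh$ near $0$ and $\Phi''>0$ on $(0,\infty)$. On the half-plane $\Sigma=\{\rho\geq0\}\subset\Hy^2$, set
\[
b=\Phi(\rho)+e^s\delta\,a\,m(az)\,w.
\]
The last term is supported in $\{\rho\geq L\}$. By \eqref{eq:rho} and Lemma~\ref{lem:convex}, $\Hess b>0$ on $\{\rho>0\}$. The gradient lines of $\rho$ are geodesics, and $\partial_\rho b=1$ at $\rho=0$, so $|\nabla b|\geq\partial_\rho b>1$ on $\{\rho>0\}$.

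Near $\rho=0$ we have $b=\sinh\rho$, so there the metric \eqref{eq:warped} is that of $\Hy^n$ around a geodesic. It therefore closes up to a complete smooth metric on $\R\times\R^{p+1}$, whose curvature operator is negative by \eqref{eq:curv}. Finally, $|\rho-L|\leq s^4\leq L/4$ on $B(o,s^4)$, so $b=e^sV(\cdot,0)$ on this ball.
\end{proof}

\subsection{Hyperbolic ends}
The next step is a warping argument in the spirit of Gromov and Thurston~\cite{grth} and Ontaneda~\cite{ont}.

\begin{proposition}\label{prop:ends}
Let $\g$ be a complete metric on $\R^n$ with negative curvature operator, and let $B$ be a geodesic ball. For all large $\Lambda$, there is a complete metric on $\R^n$ with negative curvature operator that agrees with $\g$ on $B$ and, outside a compact set, is isometric to the exterior of a ball in the hyperbolic space of curvature $-\Lambda^2$.
\end{proposition}

\begin{proof}
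In this proof $r$ is the distance from the center of $B=\{r<r_0\}$. Write $\g=\dd r^2+\g_r$, and let $S>0$ be the shape operator of the distance spheres. For a bivector $\omega$ and a vector $X$ tangent to these spheres, the Gauss, Codazzi and Riccati equations express the curvature operator on $\omega+\partial_r\wedge X$ as
\[
Q(\omega,X)=\Rm_{\g_r}(\omega,\omega)-\langle(\wedge^2S)\omega,\omega\rangle+2\,\mathcal C(\omega,X)-\langle(S'+S^2)X,X\rangle,
\]
where $\mathcal C$ is the Codazzi term. Replace $\g_r$ by $e^{2\phi(r)}\g_r$, so that $S$ becomes $S+\phi'$. On the rescaled bivector $e^{-2\phi}\omega+\partial_r\wedge e^{-\phi}X$, the new curvature operator takes the value
\begin{equation}\label{eq:Qphi}
\begin{split}
&e^{-2\phi}\Rm_{\g_r}(\omega,\omega)-\langle\wedge^2(S+\phi')\,\omega,\omega\rangle+2e^{-\phi}\mathcal C(\omega,X)\\
&\qquad-\big\langle\big(S'+\phi''+(S+\phi')^2\big)X,X\big\rangle.
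\end{split}
\end{equation}
If $\phi,\phi',\phi''\geq0$, this is at most $Q(e^{-\phi}\omega,X)$, so negativity is preserved. Take $\phi=\Lambda\phi_1$, where $\phi_1$ is convex, vanishes for $r\leq r_0$, and equals $r-r_0-\frac12$ for $r\geq r_0+1$.

On $[r_0+1,r_0+2]$, replace $\g_r$ by a smooth family, independent of $\Lambda$, that interpolates between $\g_r$ and $\g_{S^{n-1}}$. Use $\g_{S^{n-1}}$ for $r\geq r_0+2$. On that interval \eqref{eq:Qphi} equals $(-\Lambda^2+O(\Lambda))(|\omega|^2+|X|^2)$, which is negative for large $\Lambda$.

For $r\geq r_0+2$ the metric is now $\dd r^2+F^2\g_{S^{n-1}}$, with $F=Ae^{\Lambda r}$ for some $A>0$. Such a metric has negative curvature operator as long as $F''>0$ and $F'>1$. Both conditions survive if we subtract $\chi(r)e^{-\Lambda r}/(4A\Lambda^2)$ from $F$, where $\chi$ increases from $0$ to $1$ on a unit interval far enough out. Beyond that interval, $F=\Lambda^{-1}\sinh\Lambda(r-r_1)$ for some $r_1\in\R$.
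\end{proof}

\section{Evolution under Ricci flow}\label{sec:flow}

We first follow the flow of the model (Proposition~\ref{prop:model}). We then show that any flow whose initial metric contains $N_s$ stays close to it (Proposition~\ref{prop:local}), and deduce that such a flow cannot last (Proposition~\ref{prop:sing}).

We use Shi's existence theorem and local derivative estimates~\cite{shi}, including the version that is valid up to $t=0$ when the initial derivatives are bounded~\cite[Ch.~3]{mt}. We also use uniqueness of complete flows of bounded curvature~\cite{cz}, and Perelman's pseudolocality theorem~\cite{perelman} in the following form~\cite{cty,lu}.

\medskip
\noindent\textbf{(PL)} \emph{Given $n$ and $v>0$ there is $\epsilon>0$ with the following property. Let $\g(t)$, $t\in[0,T]$, be a complete Ricci flow of bounded curvature. If $|\Rm|\leq r^{-2}$ on $B_{\g(0)}(x,r)$ at time $0$, and this ball has volume at least $vr^n$, then $|\Rm|(x,t)\leq(\epsilon r)^{-2}$ for all $t\leq\min\{T,(\epsilon r)^2\}$.}

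\subsection{Flow behavior}
Given a Ricci flow $\g(t)$, define the logarithmic time $\sigma$ by $e^{2\sigma}=1+2t$. We call $e^{-2\sigma}\g(t)$ the \emph{normalized flow}. Put
\[
\theta=\frac1{100p},\qquad t_1=\theta e^{2s},\qquad\sigma_1=\tfrac12\log(1+2t_1).
\]
For large $s$ we have $\sigma_1\leq s$ and $\sigma_1=s+O(1)$. With $G$ as in \eqref{eq:G}, let
\[
\ell(\xi)=\frac{(1+\delta G(\xi))^2}{2(p-1)}>\theta.
\]
This is the extinction time of the product Ricci flow
\begin{equation}\label{eq:product}
\mathrm h_\xi(t)=2t\,\gamma_0+2(p-1)\big(\ell(\xi)-t\big)\,\g_{S^p},\qquad0<t<\ell(\xi).
\end{equation}

\begin{proposition}\label{prop:model}
There is $\delta>0$ such that, for all large $s$, the Ricci flow $\tilde\g(t)$ of $(N,\g_s)$ exists on $[0,t_1]$ and has the following properties.
\begin{enumerate}
\item[(i)] For $\sigma\in[0,\sigma_1]$, the normalized flow satisfies $|\nabla^j\Rm|\leq C_j$ and $|\dd\pi|\leq C$, and its unit balls have volume at least $c$. Moreover, $\vol\pi^{-1}(B(y,r))\leq e^{r+Cs}$ whenever $B(y,r)\subset B(o,s^4)$.
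\item[(ii)] If $x_s\in N$ and $\xi(\pi(x_s))\to\xi_\infty$ as $s\to\infty$, then $(N,e^{-2s}\tilde\g(t_1),x_s)$ converges to $(N,\mathrm h_{\xi_\infty}(\theta))$ in the smooth pointed sense.
\end{enumerate}
\end{proposition}

\begin{proof}
The metric $\g_s$ is complete, and all derivatives of its curvature are bounded uniformly in $s$. Consider the maximal solution of bounded curvature. By uniqueness and Remark~\ref{rem:ansatz}, it has the form \eqref{eq:warped}, and \eqref{eq:RF} becomes
\begin{equation}\label{eq:RFwarped}
\begin{aligned}
\partial_t\g_\Sigma&=-2K\g_\Sigma+2p\,(\Hess u+\dd u^2),\\
\partial_tu&=\Delta u+p|\nabla u|^2-(p-1)e^{-2u}.
\end{aligned}
\end{equation}
As in~\cite{list,ls}, we pull back by the diffeomorphisms of $\Sigma$ generated by $-p\nabla u$. In this gauge let $\gamma=e^{-2\sigma}\g_\Sigma$, let $K$ now denote the curvature of $\gamma$, and let $\mu=K+1$. Then
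\begin{align}
\partial_\sigma\gamma&=-2\mu\gamma+2p\,\dd u^2,\label{eq:gamma}\\
\partial_\sigma u&=\Delta_\gamma u-(p-1)e^{2\sigma-2u},\label{eq:u}\\
\partial_\sigma\mu&=\Delta_\gamma\mu+2K\mu+p\big((\Delta_\gamma u)^2-|\Hess u|^2-2K|\nabla u|^2\big),\label{eq:mu}
\end{align}
where \eqref{eq:mu} is the first variation of $K$ under \eqref{eq:gamma}.

We compare $u$ with
\[
\bar u=\tfrac12\log\big(e^{2s}V^2-2(p-1)t\big).
\]
For $t\leq t_1$ the argument of the logarithm is at least $\frac12e^{2s}V^2$. So Lemma~\ref{lem:V} gives $\|\nabla\bar u\|_{C^j}\leq C_j\delta a$ and
\[
\partial_\sigma\bar u=\Delta_{\gamma_0}\bar u-(p-1)e^{2\sigma-2\bar u}+E,\qquad\|E\|_{C^j}\leq C_j\delta a^2.
\]

Let $v=u-\bar u$, and write $\|\cdot\|_j$ for the $C^{j,1/2}$ norm on $(\Hy^2,\gamma_0)$. At $\sigma=0$ we have $\gamma=\gamma_0$, $\mu=0$ and $v=0$. Suppose that on some interval $[0,\sigma']\subset[0,\sigma_1]$,
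\begin{equation}\label{eq:boot}
\|\gamma-\gamma_0\|_2\leq\varepsilon_0,\qquad\|v\|_3\leq\sqrt\delta\,a,
\end{equation}
where $\varepsilon_0$ is a fixed number so small that the first bound implies $|\mu|\leq\frac12$. We will improve both bounds. We use parabolic Schauder estimates on unit balls and unit time intervals, in the form that involves only spatial H\"older norms~\cite{knerr}.

By \eqref{eq:boot}, $\|\nabla u\|_2\leq C\sqrt\delta\,a$. Hence the last term of \eqref{eq:mu} has $\|\cdot\|_0$-norm at most $C\delta a^2$. Since $2K\leq-1$, the maximum principle gives $|\mu|\leq C\delta a^2$, and then the Schauder estimates give $\|\mu\|_2\leq C\delta a^2$. Integrating \eqref{eq:gamma} and using $as=k$, we find
\begin{equation}\label{eq:gammaclose}
\|\gamma-\gamma_0\|_2\leq C\delta a^2s\leq Ca.
\end{equation}

Next, by \eqref{eq:u},
\[
\partial_\sigma v-\Delta_\gamma v-qv=(\Delta_\gamma-\Delta_{\gamma_0})\bar u-E,\qquad q=(p-1)e^{2\sigma-2\bar u}\,\frac{1-e^{-2v}}{v}.
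\]
By \eqref{eq:gammaclose}, the right-hand side of the equation has $\|\cdot\|_1$-norm at most $C\delta a^2$. Also $\|q\|_1\leq Ce^{2\sigma-2s}$, and the integral of this bound over $[0,\sigma_1]$ is at most $C$. The maximum principle gives $|v|\leq C\delta a^2s\leq C\delta a$, and the Schauder estimates give
\begin{equation}\label{eq:vclose}
\|v\|_3\leq C\delta a.
\end{equation}

Now fix $\delta$ so small that $C\delta\leq\frac12\sqrt\delta$. For large $s$, the estimates \eqref{eq:gammaclose} and \eqref{eq:vclose} strictly improve \eqref{eq:boot}. By continuity, they hold as long as the flow exists and $\sigma\leq\sigma_1$. The fibers of the normalized flow have radius $e^{u-\sigma}\geq c$, so by \eqref{eq:curv} its curvature is bounded by $C$. Hence the flow exists on $[0,t_1]$. Shi's estimates give the bounds on $\nabla^j\Rm$, and the lower bound on the volume of unit balls is clear.

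It remains to undo the change of gauge. By \eqref{eq:RFwarped}, in the original gauge the normalized base metric has $\sigma$-derivative of norm $O(a)$. Since $a\sigma_1\leq k$, it stays uniformly equivalent to $\gamma_0$. Likewise, the gauge diffeomorphisms move points a $\gamma_0$-distance at most $Ca\sigma_1\leq C$. As the fibers over $B(o,s^4)$ have radius at most $Cs^4e^s$, this proves (i).

A bounded displacement changes $\xi$ by $O(a)$, so (ii) can be checked in either gauge. There it follows from \eqref{eq:G}, \eqref{eq:gammaclose}, \eqref{eq:vclose}, the derivative bounds in (i), and $e^{2\sigma_1-2s}\to2\theta$.
\end{proof}

From now on $\delta$ is fixed. We say that a Riemannian $n$-manifold $(M,\g)$ \emph{almost contains $N_s$} if $N_s$ is identified with an open subset of $M$ on which
\[
\|\g-\g_s\|_{C^s(\g_s)}\leq e^{-s^2}.
\]

Closed negatively curved manifolds have no Killing fields, so we must compare the model with flows that have no symmetry. The idea is that errors grow by at most a factor $e^{Cs}$ over the interval $[0,\sigma_1]$, while the influence of $M\setminus N_s$ is much smaller than $e^{-Cs}$.

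\begin{proposition}\label{prop:local}
Let $\g(t)$, $t\in[0,t_1]$, be a complete Ricci flow of bounded curvature whose initial metric almost contains $N_s$. Let $\gamma$ and $\tilde\gamma$ now denote the normalized flows of $\g$ and $\tilde\g$. For each $j\geq2$, if $s$ is large in terms of $n$ and $j$, then
\begin{equation}\label{eq:close}
\|\gamma-\tilde\gamma\|_{C^j(\tilde\gamma)}\leq e^{-s}
\end{equation}
on $\pi^{-1}(B(o,s^4/2))\times[0,\sigma_1]$.
\end{proposition}

\begin{proof}
Let $B_i=B(o,s^4-2is^2)$ and $I_i=[0,i\tau]\cap[0,\sigma_1]$, where $\tau>0$ is a constant chosen below. We prove \eqref{eq:close} on $\pi^{-1}(B_i)\times I_i$ by induction on $i\leq s/\tau+1$. This suffices, since $2(s/\tau+1)s^2\leq s^4/2$ for large $s$. The case $i=0$ holds by hypothesis. No constant below depends on $i$.

Assume the claim for $i$. By Proposition~\ref{prop:model}(i), the metrics $\gamma(\sigma)$, $\sigma\in I_i$, have uniformly bounded curvature on $\pi^{-1}(B_i)$ and are uniformly noncollapsed there. Let $B'$ be the ball concentric with $B_i$ whose radius is smaller by $s^2/2$. We apply (PL) at the times in $I_i$, and then Shi's local estimates. This yields a constant $\tau>0$ such that, on $\pi^{-1}(B')\times I_{i+1}$,
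\begin{equation}\label{eq:crude}
|\nabla^l\Rm_\gamma|\leq C_l\quad(l\leq j+1),\qquad C^{-1}\tilde\gamma\leq\gamma\leq C\tilde\gamma.
\end{equation}

Let $h=\gamma-\tilde\gamma$, $A=\nabla-\tilde\nabla$, and let $W=\Rm-\widetilde{\Rm}$ be the difference of the $(1,3)$ curvature tensors. Differentiate the equation $\partial_\sigma h=-2(\Ric-\widetilde{\Ric})-2h$. By \eqref{eq:crude}, the resulting equation for $\tilde\nabla^lh$ is linear in $\tilde\nabla^lh$ with bounded coefficients, up to terms that are polynomial in lower derivatives. Gronwall's inequality and induction on $l$ give, on the same set,
\begin{equation}\label{eq:high}
|\tilde\nabla^lh|\leq e^{C_ls}\quad(l\leq j+1).
\end{equation}

We now use the energy method of Kotschwar~\cite{kot}. Given \eqref{eq:crude} and the bounds on $\widetilde{\Rm}$ and $\tilde\nabla\widetilde{\Rm}$, his inequalities read
\begin{gather*}
|\partial_\sigma h|\leq C(|h|+|W|),\qquad|\partial_\sigma A|\leq C(|h|+|A|+|\nabla W|),\\
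|\partial_\sigma W-\Delta W-\operatorname{div}U|\leq C(|h|+|A|+|W|),
\end{gather*}
for a tensor $U$ with $|U|\leq C(|h|+|A|)$. Put $\mathcal D=|h|^2+|A|^2+|W|^2$. Integrating by parts and absorbing the terms containing $\nabla W$, we obtain
\[
\frac{\dd}{\dd\sigma}\int\psi^2\,\mathcal D\,\dd\!\vol_\gamma\leq C\int\big(\psi^2+|\nabla\psi|^2\big)\,\mathcal D\,\dd\!\vol_\gamma
\]
for every time-independent Lipschitz function $\psi$ compactly supported in $\pi^{-1}(B')$.

Given $y\in B_{i+1}$, let $d$ be the $\gamma_0$-distance from $\pi(\cdot)$ to $y$, and take $\psi=(e^{-d}-e^{-s^2})_+$. Its support lies over $B'$, and $|\nabla\psi|\leq C(\psi+e^{-s^2})$. By Proposition~\ref{prop:model}(i) the support has volume at most $e^{s^2+Cs}$, and $\mathcal D\leq e^{Cs}$ there by \eqref{eq:high}. Thus $\mathcal E=\int\psi^2\mathcal D$ satisfies
\[
\mathcal E(0)\leq e^{Cs-s^2},\qquad\mathcal E'\leq C\mathcal E+e^{Cs-s^2}.
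\]
It follows that $\mathcal E\leq e^{Cs-s^2}$ on $I_{i+1}$, with a larger $C$.

Since $\psi\geq c$ on unit $\tilde\gamma$-balls centered over $y$, the $L^2$ norm of $h$ on these balls is at most $e^{-cs^2}$. Interpolating with \eqref{eq:high} gives $\|h\|_{C^j}\leq e^{-c_js^2}\leq e^{-s}$ over $y$. This completes the induction.
\end{proof}

\subsection{Singularity formation}
By \eqref{eq:well}, the lifetime $\ell$ of the fibers has a minimum in the interior of $D$. To turn this into a contradiction, we use a solution of the heat equation to keep track of the position of the neck. This device is akin to the centers of heat kernels introduced by Bamler~\cite{bamler}.

\begin{proposition}\label{prop:sing}
There is $T>0$ such that, for all large $s$, no complete Ricci flow of bounded curvature whose initial metric almost contains $N_s$ exists on $[0,Te^{2s}]$.
\end{proposition}

\begin{proof}
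Let $\ell_0=\ell(\xi_0)=\min_D\ell$. By \eqref{eq:well}, we can choose $\eta>0$ so small that
\[
\ell_0+4n\eta<\min_{\partial D}\ell,\qquad t_2:=\ell_0-\eta>\theta,\qquad(4n+1)\eta\leq t_2/2.
\]
Set $T=t_2+3n\eta$ and $\mathcal U=\{\xi\in D:\ell(\xi)<\ell_0+4n\eta\}$. This is an open set that contains $\xi_0$ and has closure in the interior of $D$. On $\partial\mathcal U$ we have $\ell=\ell_0+4n\eta>T$.

Suppose that flows as in the statement exist on $[0,Te^{2s}]$ for a sequence $s\to\infty$. Rescale them parabolically by $e^{-2s}$, so that they are defined on $[0,T]$. We abbreviate $\xi\circ\pi$ by $\xi$, and set
\[
\Omega=\xi^{-1}(\overline{\mathcal U})\cong\overline{\mathcal U}\times S^p,\qquad\mathcal P=(\Omega\times\{t_2\})\cup(\partial\Omega\times[t_2,T]).
\]
Thus $\mathcal P$ is the parabolic boundary of $\Omega\times[t_2,T]$.

\smallskip
\emph{Step 1: the geometry along $\mathcal P$.} Let $x_s\in\Omega$ with $\xi(x_s)\to\xi_\infty$, and let $t'\in(\theta,T]$ with $t'<\ell(\xi_\infty)$. We claim that the flows, pointed at $x_s$, converge smoothly on $[\theta,t']$ to the product flow \eqref{eq:product}.

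At time $\theta$, this follows from Propositions~\ref{prop:model}(ii) and~\ref{prop:local}. The flow $\mathrm h_{\xi_\infty}$ has uniformly bounded geometry on $[\theta,t']$. So if convergence holds up to some time, then (PL) and Shi's estimates produce subsequential limits, complete and of bounded curvature, for a further time of fixed length. By uniqueness these limits equal $\mathrm h_{\xi_\infty}$. Finitely many such steps prove the claim.

On $\mathcal P$ we have $\eta\leq\ell(\xi)-t\leq t/2$. As $p\geq2$, the scalar curvature of \eqref{eq:product} then satisfies
\[
\frac{p}{2(\ell-t)}-\frac1t\geq\frac1{2(\ell-t)}.
\]
Therefore, uniformly on $\mathcal P$ as $s\to\infty$,
\begin{equation}\label{eq:scalP}
0<\frac1{\scal}\leq2\big(\ell(\xi)-t\big)+o(1).
\end{equation}
Recall that $(\partial_t-\Delta)\scal=2|\Ric|^2\geq\frac2n\scal^2$. By the maximum principle $\scal>0$ on all of $\Omega\times[t_2,T]$, and on this set
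\begin{equation}\label{eq:invscal}
(\partial_t-\Delta)\frac1{\scal}\leq-\frac2n.
\end{equation}

\smallskip
\emph{Step 2: tracking the neck.} Fix $\chi\in C_c^\infty(\R^2)$ with $\chi=1$ on $D$. Let $\Xi$ be the $\R^2$-valued solution of $\partial_t\Xi=\Delta\Xi$ on $\pi^{-1}(\overline B(o,s^2))\times[\theta,T]$ with zero boundary values and initial value $\chi(\xi)(\xi-\xi_0)$. It is bounded independently of $s$, and its initial value has Lipschitz constant $O(a)$.

Along any of the convergent sequences of Step 1, $\Xi$ subconverges to a bounded solution of the heat equation on $\mathrm h_{\xi_\infty}$ with constant initial value. Such a solution is constant. Hence
\begin{equation}\label{eq:XiP}
\Xi=\xi-\xi_0+o(1),\qquad|\nabla\Xi|=o(1)\qquad\text{on }\mathcal P.
\end{equation}
Along any Ricci flow, $(\partial_t-\Delta)|\nabla\Xi|^2=-2|\nabla^2\Xi|^2\leq0$. So $|\nabla\Xi|=o(1)$ on all of $\Omega\times[t_2,T]$.

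Now restrict $\Xi(\cdot,T)$ to a slice $\overline{\mathcal U}\times\{\mathrm{pt}\}\subset\Omega$. By \eqref{eq:XiP}, this map is close to $\xi-\xi_0$ on $\partial\mathcal U$, so it has Brouwer degree $1$ over $0$. Thus $\Xi(x_*,T)=0$ for some $x_*\in\Omega$.

\smallskip
\emph{Step 3: the contradiction.} Since $\ell$ is continuous, $\ell(\xi_0)-t_2=\eta$ and $\xi_0\notin\partial\mathcal U$, there is $C_*$, independent of $s$, such that
\begin{align*}
2(\ell-t_2)&\leq3\eta+C_*|\xi-\xi_0|^2&&\text{on }\overline{\mathcal U},\\
2(\ell-t_2)+6\eta&\leq C_*|\xi-\xi_0|^2&&\text{on }\partial\mathcal U.
\end{align*}
On $\Omega\times[t_2,T]$ consider the function
\[
\Psi=\frac1{\scal}+\frac2n(t-t_2)-C_*|\Xi|^2.
\]
By \eqref{eq:scalP} and \eqref{eq:XiP}, we have $\Psi\leq3\eta+o(1)$ on $\mathcal P$. By \eqref{eq:invscal} and Step 2,
\[
(\partial_t-\Delta)\Psi\leq2C_*|\nabla\Xi|^2=o(1).
\]
The maximum principle gives $\Psi\leq3\eta+o(1)$ everywhere. But $\Psi(x_*,T)>\frac2n(T-t_2)=6\eta$, which is a contradiction for large $s$.
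\end{proof}

\begin{proof}[Proof of Theorem]
Fix $s$ large enough for Propositions~\ref{prop:Rn} and~\ref{prop:sing}. By Propositions~\ref{prop:Rn} and~\ref{prop:ends}, there is a complete metric on $\R^n$ with negative curvature operator that contains $(N_s,\g_s)$ and has constant curvature $-\Lambda^2$ outside a compact set. Multiply it by $\Lambda^2$ and reparametrize the radial coordinate. This gives a metric $\g_*$ on $\Hy^n$ that is standard outside a compact subset of some ball $B_R$. We take $R$ so large that $N_s\subset B_R$.

If a closed hyperbolic manifold $M$ contains an embedded copy of $B_R$, replace the metric on this ball by $\g_*$. Every metric $\g$ on $M$ that is sufficiently $C^s$-close to the result has negative curvature operator, and $(M,\Lambda^{-2}\g)$ almost contains $N_s$. By Proposition~\ref{prop:sing}, the Ricci flow of $\g$ becomes singular no later than time $\Lambda^2Te^{2s}$.
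\end{proof}

\begin{proof}[Proof of Corollary]
In Propositions~\ref{prop:local} and~\ref{prop:sing}, the assumption that the given flow has bounded curvature was used only to apply (PL). Huang and Peng~\cite{hp} proved that Perelman's pseudolocality theorem holds for all smooth complete Ricci flows. Combined with the local estimate of Chen~\cite[Thm.~3.1]{chen}, this gives (PL) for such flows. Hence Proposition~\ref{prop:sing} holds for every complete flow.

Starting with $\Hy^n$, we now build a sequence of complete metrics on $\R^n$ with negative curvature operator. At the $i$-th step, take a ball about the origin, of radius at least $i$, that contains all previous modifications. Apply Proposition~\ref{prop:ends} to it with some $\Lambda_i\geq i$. The resulting end of curvature $-\Lambda_i^2$ contains an embedded ball of radius $R/\Lambda_i$, which we replace by $(B_R,\Lambda_i^{-2}\g_*)$.

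These metrics stabilize on balls of radii tending to infinity. Their limit is complete and simply-connected, with negative curvature operator, so it is diffeomorphic to $\R^n$. It contains a copy of $(B_R,\Lambda_i^{-2}\g_*)$ for every $i$. A complete Ricci flow starting from it therefore exists for time at most $\Lambda_i^{-2}\Lambda^2Te^{2s}$ for every $i$, and this tends to $0$.
\end{proof}

\begin{remark}
The proof applies equally to $(\Hy^n,\g_*)$. Thus a compactly supported perturbation of hyperbolic space with $\sec<0$ can become singular, whereas a rotationally symmetric one cannot~\cite{bahw}. Our argument bounds the first singular time, but it does not identify the first singularity. It shows that a neck modeled on $S^{n-2}\times\R^2$ forms and cannot be survived, unless the flow has already become singular elsewhere.
\end{remark}

\end{document}
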